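\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\la{\langle}
\def\ra{\rangle}
\def\Dg{\mathcal D}
\def\Og{\mathcal O}
\def\Sg{\mathcal S}
\def\ep{\varepsilon}
\def\lam{\lambda}
\def\ph{\varphi}

\begin{document}

\title[Wave operators for $N$-body Schr\"odinger operators]
{The $L^p$-unboundedness of wave operators for $N$-body Schr\"odinger operators with rescattering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47A40; Secondary 81U10}
\keywords{$L^p$-boundedness, wave operators, $N$-body problem}

\begin{abstract}
We prove that the free channel wave operators $W_\pm$ for $N$ particles in $\R^d$, $d\ge2$, with exponentially decreasing pair potentials are unbounded in $L^1$ and in $L^\infty$ as soon as one particle interacts with two others. Nothing is assumed on the size or sign of the potentials or on the spectrum. The end point problem is thereby reduced completely to the two-body one. If all pairs interact, the norms of $W_\pm$ in $L^p$ are at least $c\max(p,p')^{N-2}$, and the weak type $(1,1)$ estimate fails for $N\geq4$. If moreover $N\ge4$, the potentials are Schwartz functions and two particles of comparable mass can bind, then $W_\pm$ are unbounded in $L^p$ for $1\le p<1+1/d$ and for $p>2$.
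\end{abstract}

\maketitle

\section{Introduction and theorem}

Let $N\ge2$ particles with masses $m_j>0$ move in $\R^d$, $d\ge2$. Their Hamiltonian in $L^2((\R^d)^N)$ is
\[
H=H_0+\sum_{i<j}V_{ij}(x_i-x_j),\qquad H_0=\sum_{j}\frac{D_j^2}{2m_j},\qquad D_j=-i\nabla_{x_j}.
\]
Throughout, the potentials are real and $|V_{ij}(x)|\le Ce^{-c|x|}$ with some $c>0$. By Cook's argument the strong limits
\[
W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}
\]
exist. They are the wave operators of the channel in which all particles become free. They satisfy $F(H)W_\pm=W_\pm F(H_0)$, so $L^p$ bounds for $W_\pm$ transfer estimates for functions of $H_0$ to functions of $H$ on the range of $W_\pm$.

For $N=2$ the problem reduces to $h_{12}=-\Delta/2m_{12}+V_{12}$ on $\R^d$, where $m_{ij}=m_im_j/(m_i+m_j)$. The basic result is the following.

\begin{theorem}[\cite{Ya1,Ya2}]\label{th:two}
Let $N=2$, $d\ge3$ and $V_{12}\in\Sg(\R^d)$. If zero is neither an eigenvalue nor a resonance of $h_{12}$, then $W_\pm$ are bounded in $L^p$ for all $1\le p\le\infty$.
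\end{theorem}

For $d=3$, Beceanu and Schlag \cite{BS} express $W_\pm$ as absolutely convergent superpositions of Euclidean motions with bounded coefficients. The known obstructions to Theorem \ref{th:two} are singularities at zero energy \cite{Ya3}, rough potentials \cite{EGG}, slow decay \cite{HT} and low dimension \cite{HY,CMY1}. The end points $p=1,\infty$ have recently been studied in detail in \cite{HY,CMY1,CMY2}.

For $N\ge3$ the $L^2$ theory is classical \cite{IO,SS}. For small potentials there are also Strichartz estimates \cite{Ho} and bounds in Sobolev spaces \cite{Ya4}. We know of no work which decides whether Theorem \ref{th:two} extends to $N\geq 3$, even for small potentials in $C_0^\infty$. We show here that it extends only in the trivial case of independent pairs.

\begin{definition}
Particles $i$ and $j$ \emph{interact} if $V_{ij}\not\equiv0$. We write $\|W_\pm\|_p$ for the least $M\in[0,\infty]$ such that $|\la W_\pm f,g\ra|\le M\|f\|_p\|g\|_{p'}$ for all $f,g\in\Sg$. Here $1/p+1/p'=1$, and we set $p^*=\max(p,p')$.
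\end{definition}

\begin{theorem}\label{th:main}
{\rm(1)} Let $p=1$ or $p=\infty$. Then $W_\pm$ are bounded in $L^p$ if and only if no particle interacts with two others and the two-body wave operators of all interacting pairs are bounded in $L^p(\R^d)$.

\noindent{\rm(2)} Suppose that particle $1$ interacts with the particles $2,\dots,r+1$, $r\ge2$. If $r\ge3$, assume that $m_1<4m_j$ for $2\le j\le r+1$. Then there is $c>0$ such that
\begin{equation}\label{eq:growth}
\|W_\pm\|_p\ge c\,(p^*)^{r-1},\qquad 1\le p\le\infty .
\end{equation}
If $r\ge3$, neither $W_\pm$ nor $W_\pm^*$ are of weak type $(1,1)$.

\noindent{\rm(3)} Let $N\ge4$, $V_{ij}\in\Sg(\R^d)$ for $i<j\le4$, and $1/3<m_1/m_2<3$. Suppose that $h_{12}$ has a negative eigenvalue and that each of the particles $3$ and $4$ interacts with $1$ or with $2$. Then $W_\pm$ are unbounded in $L^p$ for $1\le p<1+1/d$ and for $2<p\le\infty$.
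\end{theorem}

If all pairs interact, we may take a lightest particle as particle $1$, and \eqref{eq:growth} holds with the exponent $N-2$. The proof of (2) uses only functions whose Fourier transforms are supported in a fixed compact set away from the origin. For them the $L^1$ and Hardy space norms are equivalent. Hence, under the hypothesis of (2), $W_\pm$ map neither the Hardy space into $L^1$ nor $L^\infty$ into $BMO$. No formula of the type in \cite{BS} can hold either. We prove no upper bounds for $1<p<\infty$, and we do not claim that the exponents $r-1$ and $1+1/d$ are optimal.

Our argument has some resemblance to the way in which unboundedness is proved in \cite{Ya3}. There one splits off the part of the wave operator which carries the resonance. That part is a product of two simple factors, and on the Fourier side the Hausdorff--Young inequality shows which $p$ its singularity excludes. We study a singularity at \emph{positive} energy. It is the pole of the scattering operator $S=W_+^*W_-$ which arises when a particle, or a bound pair, flies freely between two distant collisions.

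Such poles are well known \cite{RST,CN,FM}; see \cite{Va} for the microlocal theory of many-body scattering. Factorization for widely separated collisions is the macroscopic causality of \cite{IS}. We prove the versions we need directly, with no information on the thresholds of the subsystems. Our use of large velocities is borrowed from \cite{EW}.

The paper is organized as follows. In \S2 we turn an $L^p$ bound for $W_-$ into two bounds for $S$. In \S3 we show that a wave packet which is aimed at one collision feels no other interaction for a long time. In \S4 we prove (1) and (2) by letting particle $1$ hit $r$ particles in turn, which produces $r-1$ poles. In \S5 we prove (3). There the binding energy makes the position of the pole depend on the total energy, and a logarithmic divergence becomes a power. Complex conjugation exchanges $W_+$ and $W_-$, so we treat $W_-$ only.

\section{Preliminaries}

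We write $\|\cdot\|$ for the $L^2$ norm and $\hat f$ for the unitary Fourier transform. We set $E_j(\xi_j)=|\xi_j|^2/2m_j$, $E=\sum E_j$ and $P=\sum\xi_j$. The vectors $\xi_j/m_j$ are the \emph{velocities} at $\xi$. Let $\Dg$ be the space of $f$ such that $\hat f\in C_0^\infty$ and the velocities are pairwise distinct on $\operatorname{supp}\hat f$. The symbol $O(\rho^{-\infty})$ means $O(\rho^{-M})$ for every $M$, in the $L^2$ norm when it refers to functions.

For a set $G$ of particles, let $V_G$ be the sum of the $V_{ij}$ with $i,j\in G$, and let $H_G=H_0+V_G$. Let $W_\pm^G$ and $S_G$ be the corresponding wave and scattering operators. We often use Cook's estimate
\begin{equation}\label{eq:cook}
\|e^{-itH_G}W_\pm^Gf-e^{-itH_0}f\|\le\Big|\int_t^{\pm\infty}\|V_Ge^{-isH_0}f\|\,ds\Big| .
\end{equation}

The first lemma allows us to discard particles.

\begin{lemma}\label{lm:sub}
Let $w_-$ be the wave operator of the system formed by the particles of $G$ alone, and let $\xi^0\in(\R^d)^G$ have distinct velocities. There are a neighborhood $\Og$ of $\xi^0$ and a constant $C$ such that, for all $p$,
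\begin{equation}\label{eq:local}
|\la w_-f,g\ra|\le C\|W_-\|_p\|f\|_p\|g\|_{p'},\qquad \hat f\in C_0^\infty(\Og),\quad g\in\Sg .
\end{equation}
\end{lemma}

\begin{proof}
Choose velocities for the other particles so that all $N$ velocities $v_j$ are distinct. Let $f_1\neq0$ be a function of the other particles, with $\hat f_1\in C_0^\infty$ supported close to the corresponding momenta. Since $d\ge2$, there are $b_j\in\R^d$, with $b_j=0$ for $j\in G$, such that $b_i-b_j\notin\R(v_i-v_j)$ unless both $i$ and $j$ are in $G$.

Let $H^R$ and $W_-^R$ be the conjugates of $H$ and $W_-$ by the translation $x\mapsto x+Rb$. As $R\to\infty$, $H^R-H_G\to0$ strongly. If the supports are small, non-stationary phase also gives
\[
\int_\R\|(H^R-H_G)e^{-itH_0}(f\otimes f_1)\|\,dt\to0 .
\]
Hence Cook's integral for $W_-^R(f\otimes f_1)$ converges to that for $W_-^G(f\otimes f_1)=w_-f\otimes f_1$. Now pair with $g\otimes f_1$ and use $\|W_-^R\|_p=\|W_-\|_p$.
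\end{proof}

Let $\nu$ be the dimension of the configuration space of the system at hand. Write $\xi=\lam\omega$, where $\lam=\sqrt{2E(\xi)}$ and $\omega\in\Sigma=\{2E=1\}$, and put
\[
[f]_p=\Big\|\int_0^\infty e^{is\lam}\hat f(\lam\omega)\lam^{(\nu-1)/2}d\lam\Big\|_{L^p(\R_s\times\Sigma_\omega)} .
\]

\begin{lemma}\label{lm:far}
In the situation of Lemma \ref{lm:sub}, the scattering operator $S$ of the subsystem satisfies, for $\hat f\in C_0^\infty(\Og)$ and $g\in\Dg$,
\begin{align}
|\la Sf,g\ra|&\le C\|W_-\|_p\|\hat f\|_p\|\hat g\|_{p'},\label{eq:far1}\\
|\la Sf,g\ra|&\le C\|W_-\|_p[f]_p[g]_{p'},\label{eq:far2}
\end{align}
where $C$ is independent of $p$.
\end{lemma}

\begin{proof}
Let $F=H_0$ or $F=\sqrt{2H_0}$. By \eqref{eq:cook} and non-stationary phase, $(w_+-1)e^{-itF}g\to0$ as $t\to+\infty$. Since $S$ commutes with $F$,
\[
\la Sf,g\ra=\lim_{t\to+\infty}\la w_-e^{-itF}f,e^{-itF}g\ra .
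\]
We apply \eqref{eq:local} and rescale the coordinates so that $H_0=-\Delta/2$. The explicit kernel of $e^{-itH_0}$ gives $t^{\nu(1/2-1/p)}\|e^{-itH_0}f\|_p\to\|\hat f\|_p$. This proves \eqref{eq:far1}.

For $F=|D|$ and $x=(t+s)\omega$, $|x|\ge t/2$, stationary phase on the sphere gives
\[
e^{-itF}f(x)=\frac{c_\nu}{|x|^{(\nu-1)/2}}\int_0^\infty e^{is\lam}\hat f(\lam\omega)\lam^{(\nu-1)/2}d\lam
+O\big(|x|^{-(\nu+1)/2}\la s\ra^{-M}\big).
\]
For $|x|\le t/2$ the left side is $O(t^{-\infty})$. Thus $t^{(\nu-1)(1/2-1/p)}\|e^{-itF}f\|_p\to|c_\nu|[f]_p$, and \eqref{eq:far2} follows.
\end{proof}

Next is a maximal velocity bound. The proof uses the wave equation as in \cite{CGT}.

\begin{lemma}\label{lm:speed}
Let $h=-\Delta/2+V$ on a Euclidean space, with $V$ real and $|V|\le a$. Let $E_*>0$, $\theta\in C_0^\infty((-\infty,E_*))$ and $c>\sqrt{2(E_*+a)}$. If $\operatorname{dist}(Y,Y')\ge\rho\ge\max(1,c|t|)$, then
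\[
\|1_{Y'}e^{-ith}\theta(h)1_Y\|\le C_M\rho^{-M}\qquad\text{for every }M.
\]
\end{lemma}

\begin{proof}
Let $F_t(s)=(2\pi)^{-1}\int_\R\theta(\sigma^2/2-a)e^{-it(\sigma^2/2-a)-is\sigma}d\sigma$. Then
\begin{equation}\label{eq:cos}
e^{-ith}\theta(h)=\int_\R F_t(s)\cos\big(s\sqrt{2(h+a)}\big)\,ds .
\end{equation}
The cosine propagates supports with speed at most one, so only $|s|\ge\rho$ contributes. There $F_t(s)=O(|s|^{-\infty})$ by integration by parts.
\end{proof}

Suppose that $u=\theta(H_G)u$ and $\la x\ra^Mu\in L^2$ for all $M$. Then the lemma gives
\begin{equation}\label{eq:moment}
\|e^{-itH_G}u\|_{L^2(|x|\ge\rho)}\le C_M\rho^{-M},\qquad\rho\ge1+C|t| .
\end{equation}
This applies to $u=W_\pm^Gf$ if $\hat f\in C_0^\infty$ and the velocities in $G$ are distinct on its support. Indeed, $u=\theta(H_G)e^{\pm isH_G}e^{\mp isH_0}f+O(s^{-\infty})$ as $s\to+\infty$ by \eqref{eq:cook}. The lemma then shows that $\|u\|_{L^2(|x|\ge Cs)}=O(s^{-\infty})$.

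We use the following standard facts on $h_{ij}$ (see \cite{Ag,Yaf}). It has no positive eigenvalues, and its wave operators are complete. In terms of the relative momenta, its scattering operator has the kernel
\begin{equation}\label{eq:twobody}
\delta(\kappa'-\kappa)-2\pi i\,\delta\Big(\frac{|\kappa'|^2-|\kappa|^2}{2m_{ij}}\Big)\tau_{ij}(\kappa',\kappa).
\end{equation}
The amplitude $\tau_{ij}$ is smooth on $\{|\kappa'|=|\kappa|>0\}$, and
\[
\tau_{ij}(\kappa',\kappa)=(2\pi)^{-d/2}\hat V_{ij}(\kappa'-\kappa)+O(|\kappa|^{-1})\qquad(|\kappa|\to\infty).
\]

Finally we fix two orthogonal unit vectors $e,e_\perp\in\R^d$ such that no nonzero $\hat V_{ij}$ vanishes identically on the hyperplane $e^\perp$. This is possible because each nonzero $\hat V_{ij}$ is real analytic, so that the bad directions form a closed nowhere dense set.

\section{Wave packets aimed at one collision}

In what follows $T$ is a real parameter of fixed sign, and $|T|\to\infty$.

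\begin{definition}
Consider lines $x_j(t)=Tb_j+tv_j$, one for each particle, with pairwise distinct $v_j$. Put $\xi^0=(m_jv_j)_j$. An \emph{$\eta$-packet} along these lines is a function $\psi$ of the form
\[
\hat\psi(\xi)=e^{isE(\xi)-iy\cdot\xi}\chi(\xi),\qquad |s|\le2|T|,\quad|y-x(s)|\le\eta|T|,
\]
where $\chi\in C_0^\infty(\{|\xi-\xi^0|<\eta\})$ is independent of $T$. We say that $u(t)$ \emph{lives} in a set if its $L^2$ norm on the complement is $O((|T|+|t|)^{-\infty})$.
\end{definition}

All estimates for packets will be uniform in $s$ and $y$. By non-stationary phase,
\begin{equation}\label{eq:free}
e^{-itH_0}\psi\ \text{ lives in }\ \{|x-x(t)|\le C\eta(|T|+|t|)\}.
\end{equation}
If two lines do not meet for $t\le t_1$, where $t_1$ is a multiple of $T$, then their distance is at least $c(|T|+|t|)$ for these $t$.

For a set $G$, let $M_G$ be its total mass. Let $v_G$ be the velocity of its center of mass and $E_G=\frac12\sum_{j\in G}m_j|v_j-v_G|^2$. Define
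\[
s_G=|v_G|+\max_{j\in G}\big\{2(E_G+\|V_G\|_\infty)(m_j^{-1}-M_G^{-1})\big\}^{1/2}.
\]

\begin{lemma}\label{lm:cloud}
Suppose that the lines of $G$, $|G|\ge2$, pass through one point $z$ at one time $t_0$. Let $t_1=t_0+|T|/2$, and let $\mathcal B$ be the closed ball with center $z$ and radius $s_G|T|/2$. Assume the following.
\begin{enumerate}
\item[\rm(a)] A line from $G$ does not meet a line from outside $G$ for $t\le t_0$, and two lines from outside $G$ do not meet for $t\le t_1$.
\item[\rm(b)] The lines from outside $G$ do not enter $\mathcal B$ for $t_0\le t\le t_1$.
\end{enumerate}
Then, if $\eta$ is small, $\eta$-packets satisfy
\begin{equation}\label{eq:cloud}
e^{-it_1H}W_-\psi=e^{-it_1H_G}W_-^G\psi+O(|T|^{-\infty}).
\end{equation}
Moreover, there is a ball $\mathcal B'$ such that this function lives where $x_j\in\mathcal B'$ for $j\in G$ and $\operatorname{dist}(x_j,\mathcal B')\ge c|T|$ for $j\notin G$. The same statements hold for $W_+$, with time reversed and $t_1=t_0-|T|/2$.
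\end{lemma}

\begin{proof}
Put $u(t)=e^{-itH_G}W_-^G\psi$. We take $\ep>0$ small and then $\eta$ much smaller than $\ep$. Let $t_*=t_0-\ep|T|$. By \eqref{eq:cook} and \eqref{eq:free},
\[
u(t)=e^{-itH_0}\psi+O((|T|+|t|)^{-\infty}),\qquad t\le t_* .
\]
By (a), $(H-H_G)u(t)=O((|T|+|t|)^{-\infty})$ for these $t$.

Now let $t_*\le t\le t_1$. Let $x_G$ be the center of mass of $G$, and let $\tilde x$ be the internal coordinate of $G$, with the norm $|\tilde x|^2=\sum_{j\in G}m_j|x_j-x_G|^2$. The operators $W_-^G$ and $e^{-itH_G}e^{itH_0}$ act on $\tilde x$ only. Hence, on the set where $u(t)$ lives, $x_G$ and the $x_j$ with $j\notin G$ are within $C\eta|T|$ of their lines.

The internal Hamiltonian of $G$ is $\tilde h_G=-\Delta_{\tilde x}/2+V_G$. By intertwining, $u=\theta(\tilde h_G)u$ for some $\theta\in C_0^\infty((-\infty,E_G+\ep^2))$. Also $u(t_*)$ lives in $\{|\tilde x|\le C\ep|T|\}$. By Lemma \ref{lm:speed}, $u(t)$ lives in
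\[
|\tilde x|\le\{2(E_G+\|V_G\|_\infty)\}^{1/2}|T|/2+C\ep|T| .
\]
For $j\in G$ the Schwarz inequality gives $|x_j-x_G|\le(m_j^{-1}-M_G^{-1})^{1/2}|\tilde x|$. So these $x_j$ are within $C\ep|T|$ of $\mathcal B$. For small $\ep$, (a) and (b) keep the other particles at a distance $c|T|$ from this larger ball and from each other. Therefore $(H-H_G)u(t)=O(|T|^{-\infty})$.

Since $e^{-itH}W_-\psi-u(t)\to0$ as $t\to-\infty$, Duhamel's formula gives \eqref{eq:cloud}.
\end{proof}

We shall verify (b) with the help of a large parameter $v$.

\begin{lemma}\label{lm:gamma}
Suppose that some particles of $G$, of total mass $m_*<M_G$, have velocities $ve+O(1)$, and that the others have velocities $O(1)$. Suppose that each $j\in G$ either satisfies $m_*<4m_j$ or is the only slow particle of $G$. Then $s_G\le\gamma v+O(1)$ as $v\to\infty$, with a constant $\gamma<2$.
\end{lemma}

\begin{proof}
Let $\alpha=m_*/M_G$. Then $|v_G|=\alpha v+O(1)$ and $2E_G=m_*(1-\alpha)v^2+O(v)$. So we may take the maximum over $j$ of
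\[
\gamma_j=\alpha+\{(1-\alpha)(m_*/m_j-\alpha)\}^{1/2}.
\]
By the Schwarz inequality $\gamma_j\le(m_*/m_j)^{1/2}$. If $m_j=M_G-m_*$, then $\gamma_j=2\alpha$.
\end{proof}

\section{The case a particle interacts with several others}

In this section we prove Theorem \ref{th:main}\,(1) and (2). We assume the hypothesis of (2).

\subsection{A chain of collisions}
For $2\le j\le r+1$ choose $q_j\in e^\perp$ such that $\hat V_{1j}(q_j)\ne0$ and $q_j\cdot e_\perp>0$. This is possible because $|\hat V_{1j}|$ is even. Then choose $w_j\in e^\perp$ so that the $2r$ vectors $w_j$ and $w_j-q_j/m_j$ are distinct. Put $u_{r+1}=ve$ and define, for $j=r+1,\dots,2$,
\[
Q_j=q_j+\delta_je,\qquad u_{j-1}=u_j+Q_j/m_1,\qquad w_j'=w_j-Q_j/m_j .
\]
Here $\delta_j=O(1/v)$ is the small root of $(u_j-w_j)\cdot Q_j+|Q_j|^2/2m_{1j}=0$.

Thus $(u_j,w_j)\to(u_{j-1},w_j')$ is a collision of the particles $1$ and $j$ which conserves momentum and energy. For large $v$ the amplitude $\tau_{1j}$ is nonzero at this collision, and $w_j'\ne w_j$. We fix $v$ so large that this and the finitely many requirements below are met.

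Let $S_n$ be the scattering operator of the particles $1,\dots,n$. We regard its kernel in momentum space as a distribution:
\[
S_n[K]=\la S_nf,g\ra\qquad\text{if}\quad K(\xi',\xi)=\overline{\hat g(\xi')}\hat f(\xi).
\]
Let $z_n=(\xi',\xi)$ be the point with outgoing velocities $(u_1,w_2',\dots,w_n')$ and incoming velocities $(u_n,w_2,\dots,w_n)$.

\begin{proposition}\label{pr:test}
Let $2\le n\le r+1$, and let $\Og$ be a neighborhood of $z_n$. There are $K_L\in C_0^\infty(\Og)$, defined for $L\ge L_0$, such that
\[
|\partial^\alpha K_L|\le C_\alpha L^{|\alpha|}\ \text{ for all }\alpha,\qquad |S_n[K_L]|\ge c(\log L)^{n-2}.
\]
\end{proposition}

\subsection{Factorization}
Let $n\ge3$, and consider the system of the particles $1,\dots,n$. Put $A=\{1,n\}$, $B=\{1,\dots,n-1\}$ and $u=u_{n-1}$. With $2\le j<n$, define incoming and outgoing lines by
\begin{align*}
x_1(t)&=tu_n,& x_j(t)&=Tu+(t-T)w_j,& x_n(t)&=tw_n,\\
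x_1'(t)&=Tu+(t-T)u_1,& x_j'(t)&=Tu+(t-T)w_j',& x_n'(t)&=tw_n'.
\end{align*}
The incoming lines of $A$ meet at the origin at time $0$. The outgoing lines of $B$ meet at $Tu$ at time $T$.

\begin{lemma}\label{lm:fact}
Let $\psi$ and $\psi'$ be $\eta$-packets, with $s=0$, along the incoming and the outgoing lines. If $\eta$ is small, then
\[
\la S_n\psi,\psi'\ra=\begin{cases}\la S_BS_A\psi,\psi'\ra+O(T^{-\infty}),&T\to+\infty,\\ O(|T|^{-\infty}),&T\to-\infty.\end{cases}
\]
\end{lemma}

\begin{proof}
Put $t_1=T-|T|/2$. Then $\la S_n\psi,\psi'\ra=\la e^{-it_1H}W_-\psi,e^{-it_1H}W_+\psi'\ra$.

(i) We first record the geometry for large $v$. If $x_n(t)=x_j(t)$, then $t(w_n-w_j)=T(u-w_j)$. This is impossible, because $w_n-w_j$ is a nonzero vector in $e^\perp$ while $u-w_j=ve+O(1)$. In the same way $x_n'$ never meets $x_j'$.

If $x_n'(t)=x_1'(t)$, then $t(w_n'-u_1)=T(u-u_1)$. This is impossible too, because $u-u_1$ tends to the nonzero vector $-\sum_{j<n}q_j/m_1\in e^\perp$ as $v\to\infty$. Finally, $x_1$ can meet $x_j$ only when $t/T=1+O(1/v)$.

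For $|t-T|\le|T|/2$ we have $|x_n'(t)-Tu|\ge(v-O(1))|T|$. By Lemma \ref{lm:gamma} this exceeds $s_B|T|/2$. So Lemma \ref{lm:cloud} applies to $B$ for both signs of $T$:
\[
e^{-it_1H}W_+\psi'=u_B+O(|T|^{-\infty}),\qquad u_B=e^{-it_1H_B}W_+^B\psi' .
\]
Particle $n$ is free under $H_B$. Hence $u_B=\theta(D_n)u_B$ for a real $\theta\in C_0^\infty$ supported within $2\eta$ of $m_nw_n'$.

(ii) Let $T<0$, so that $t_1=3T/2$. No two incoming lines meet for $t\le t_1$. By \eqref{eq:cook}, $e^{-it_1H}W_-\psi=e^{-it_1H_0}\psi+O(|T|^{-\infty})$. Since $w_n\ne w_n'$, we have $\theta(D_n)\psi=0$. This proves the second assertion.

(iii) Let $T>0$, so that $t_1=T/2$. For $0\le t\le t_1$ we have $|x_j(t)|\ge(v-O(1))T>s_AT/2$. By Lemma \ref{lm:cloud} and the completeness of the two-body wave operators,
\[
e^{-it_1H}W_-\psi=e^{-it_1H_A}W_+^AS_A\psi+O(T^{-\infty}).
\]
By \eqref{eq:twobody},
\[
\widehat{S_A\psi}(\xi)=\hat\psi(\xi)+\int_{\mathbb S^{d-1}}k(\xi,\sigma)\hat\psi(\xi^\sigma)\,d\sigma .
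\]
Here $k$ is smooth, and $\xi^\sigma$ arises from $\xi$ when the relative momentum $\kappa$ of $A$ is replaced by $|\kappa|\sigma$. Since $|y_1|,|y_n|\le\eta T$, the gradient of the phase $y\cdot\xi^\sigma$ in $(\xi_1,\xi_n)$ is $O(\eta T)$. Integration by parts shows that $e^{-itH_0}S_A\psi$ lives within $C\eta(T+|t|)$ of the set
\[
\big\{x:\ x_1=t\xi_1/m_1,\ x_n=t\xi_n/m_n,\ x_j=x_j(t)\ (2\le j<n),\ \xi\in\operatorname{supp}\widehat{S_A\psi}\big\}.
\]
On this support $|\kappa|$ is bounded below. So \eqref{eq:cook} gives
\[
e^{-it_1H_A}W_+^AS_A\psi=e^{-it_1H_0}S_A\psi+O(T^{-\infty}).
\]

The same description applies to $\tilde\psi=\theta(D_n)S_A\psi$. On its Fourier support, conservation of momentum gives $\xi_1/m_1=u+O(\eta)$. The lines $tu$ and $x_j(t)$ meet only at $t=T$. Hence \eqref{eq:cook} also gives $e^{-it_1H_0}\tilde\psi=e^{-it_1H_B}W_-^B\tilde\psi+O(T^{-\infty})$. Thus, modulo $O(T^{-\infty})$,
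\[
\la S_n\psi,\psi'\ra=\la e^{-it_1H_0}\tilde\psi,u_B\ra=\la W_-^B\tilde\psi,W_+^B\psi'\ra=\la S_BS_A\psi,\psi'\ra .\qedhere
\]
\end{proof}

\subsection{Test kernels}
\begin{proof}[Proof of Proposition \ref{pr:test}]
For $n=2$, \eqref{eq:twobody} shows that $S_2$ vanishes in no neighborhood of $z_2$. So a fixed $K$ will do. Let $n\ge3$, and assume the proposition for $n-1$. Define
\[
k=\xi_1'+\sum_{j=2}^{n-1}(\xi_j'-\xi_j),\qquad
\phi=E_1(k)+\sum_{j=2}^{n-1}E_j(\xi_j)-\sum_{j=1}^{n-1}E_j(\xi_j').
\]
These functions do not depend on $\xi_1,\xi_n,\xi_n'$. At $z_n$ we have
\[
k=m_1u,\qquad -T\nabla_\xi\phi=x(0),\qquad T\nabla_{\xi'}\phi=x'(0).
\]

(i) Let $\chi,\chi'$ be real cutoffs as in the definition of the two packets, equal to $1$ near the centers of their supports. Shrink $\Og$ so that $\chi'(\xi')\chi(\xi)=1$ and $|\nabla\phi-\nabla\phi(z_n)|\le\eta/2$ on $\Og$. Let $a\in C_0^\infty(\Og)$ satisfy $|\partial^\alpha a|\le C_\alpha|T|^{|\alpha|/2}$. By Fourier inversion,
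\[
e^{iT\phi}a=\iint J(y',y)\,e^{iy'\cdot\xi'}\chi'(\xi')\,e^{-iy\cdot\xi}\chi(\xi)\,dy'dy .
\]
The function $J$ is bounded. By non-stationary phase, the integral of $|J|$ over $|(y',y)-(x'(0),x(0))|\ge\eta|T|$ is $O(|T|^{-\infty})$. Lemma \ref{lm:fact} therefore gives
\begin{equation}\label{eq:onesided}
S_n[e^{iT\phi}a]=1_{\{T>0\}}\,(S_BS_A)[e^{iT\phi}a]+O(|T|^{-\infty}).
\end{equation}

(ii) We now choose $a$. Let $\beta(\xi_1,\xi_n,\xi_n')\ge0$ be a bump function with small support, positive at $(m_1u_n,m_nw_n,m_nw_n')$. Write $S_A(\zeta,\xi_n';\xi_1,\xi_n)$ for the kernel of $S_A$ in the variables of $A$, and set
\[
\mu(\zeta)=\int S_A(\zeta,\xi_n';\xi_1,\xi_n)\,\beta\,d\xi_n'd\xi_1d\xi_n .
\]
The first term of \eqref{eq:twobody} does not contribute, because $\xi_n\ne\xi_n'$ on the support of $\beta$. So $\mu$ is smooth. Since $\tau_{1n}$ is nonzero at our collision, $\mu(m_1u)\neq0$.

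Let $K'$ be the test kernel for $n-1$ with parameter $L^{1/4}$. We take it supported so close to $z_{n-1}$ that
\[
a=\beta\,\mu(k)^{-1}K'(\xi_1',\dots,\xi_{n-1}';k,\xi_2,\dots,\xi_{n-1})
\]
belongs to $C_0^\infty(\Og)$. It satisfies the bounds in (i), uniformly for $|T|\ge L^{1/2}$.

Integrating against the kernel of $S_A$, we find
\[
(S_BS_A)[e^{iT\phi}a]=S_{n-1}\big[e^{iT\phi}\mu(\zeta)\mu(k)^{-1}K'(\xi_1',\dots,\xi'_{n-1};k,\xi_2,\dots,\xi_{n-1})\big].
\]
On the right, $\zeta$ is the incoming momentum of particle $1$. The operator $S_{n-1}$ commutes with the total momentum and with $H_0$. So its kernel is annihilated by multiplication by $k-\zeta$, and then also by $\phi$. By Taylor's formula we may put $\phi=0$ and $k=\zeta$. The right side is therefore $S_{n-1}[K']$.

(iii) Finally define
\[
K_L=a\int_{L^{1/2}}^{L}\frac{e^{iT\phi}-e^{-iT\phi}}{T}\,dT .
\]
The integral is a bounded function of $\phi$, uniformly in $L$, and its $j$-th derivative is $O(L^j)$. Hence $|\partial^\alpha K_L|\le C_\alpha L^{|\alpha|}$. By \eqref{eq:onesided},
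\[
S_n[K_L]=\tfrac12(\log L)\,S_{n-1}[K']+O(L^{-\infty}).
\]
This completes the induction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th:main}\,(2).}
Let $n=r+1$ and $\nu=nd$. Take $\Og$ so small that \eqref{eq:far1} applies near it. Suppose first that $p\le2$. Split $K_L$ by a smooth partition of unity $\{\chi_Q(\xi)\}$ at scale $1/L$; there are $O(L^\nu)$ terms. Expand each term in a Fourier series in $\xi$ on a cube of side $C/L$:
\[
K_L=\sum_Q\sum_{l\in\mathbb Z^\nu}\chi_Q(\xi)e^{icLl\cdot\xi}g_{Q,l}(\xi'),\qquad\|g_{Q,l}\|_\infty\le C\la l\ra^{-\nu-1}.
\]
The $g_{Q,l}$ are smooth and are supported in a fixed compact set. By \eqref{eq:far1},
\[
|S_n[K_L]|\le C\|W_-\|_pL^{\nu-\nu/p}=C\|W_-\|_pL^{\nu/p^*}.
\]
For $p\ge2$ we exchange the roles of $\xi$ and $\xi'$ and reach the same bound. Proposition \ref{pr:test} now gives
\[
\|W_-\|_p\ge c(\log L)^{r-1}L^{-\nu/p^*}.
\]
We take $L=L_0e^{p^*}$, or let $L\to\infty$ if $p^*=\infty$. This proves \eqref{eq:growth}.

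If $W_-$ or $W_-^*$ were of weak type $(1,1)$, the Marcinkiewicz theorem would bound its norm in $L^p$ by $C/(p-1)$ as $p\downarrow1$. For $r\ge3$ this contradicts \eqref{eq:growth}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{th:main}\,(1).}
If some particle interacts with two others, apply \eqref{eq:growth} with $r=2$, for which the masses are arbitrary. Otherwise the interacting pairs are disjoint. After a linear change of variables, $W_-$ is then the tensor product of their two-body wave operators and an identity. Such a product is bounded in $L^p$ exactly when every factor is. \qed

\section{The case a pair has a bound state}

In this section we prove Theorem \ref{th:main}\,(3). By Lemmas \ref{lm:sub} and \ref{lm:far} we may work with the particles $1,\dots,4$ alone. Put
\[
A=\{1,2,3\},\quad B=\{1,2,4\},\quad I_A=V_{13}+V_{23},\quad H_{12}=H_0+V_{12}.
\]
Let $E_b<0$ be the lowest eigenvalue of $h_{12}$. It is simple and isolated, and it has a real normalized eigenfunction $\ph\in\Sg$. Let $m_0=m_1+m_2$, let $x_0$ be the center of mass of the pair, and let $E_0(\zeta_0)=|\zeta_0|^2/2m_0$. The map
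\[
(\iota a)(x)=\ph(x_1-x_2)\,a(x_0,x_3,x_4)
\]
is an isometry. It satisfies $H_{12}\iota=\iota H_b$, where $H_b$ is the Fourier multiplier with symbol $E_0(\zeta_0)+E_3(\zeta_3)+E_4(\zeta_4)+E_b$.

\subsection{Formation and breakup of the pair}
We quote two results for many-body Hamiltonians $\tilde h$ with potentials in $\Sg$ and with the center of mass removed. There are no positive eigenvalues or thresholds \cite{FH}. Consequently $\la\tilde x\ra^{-s}(\tilde h-\lam\mp i0)^{-1}\la\tilde x\ra^{-s}$ is of class $C^k$ in $\lam>0$ if $s>k+1/2$ \cite{JMP}. Integration by parts in Stone's formula then gives, for $\theta\in C_0^\infty((0,\infty))$,
\begin{equation}\label{eq:decay}
\|\la\tilde x\ra^{-s}e^{-it\tilde h}\theta(\tilde h)\la\tilde x\ra^{-s}\|\le C\la t\ra^{-k},\qquad s>k+\tfrac12 .
\end{equation}

\begin{lemma}\label{lm:R}
There are contractions $R_A$ and $R_B$ such that, for $f,g\in\Dg$, the functions $\widehat{R_Af}$ and $\widehat{R_Bg}$ are in $C_0^\infty$ and
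\begin{align*}
\iota^*e^{-itH_A}W_-^Af&=e^{-itH_b}R_Af+O(t^{-\infty}),&&t\to+\infty,\\
\iota^*e^{-itH_B}W_+^Bg&=e^{-itH_b}R_Bg+O(|t|^{-\infty}),&&t\to-\infty .
\end{align*}
Both intertwine $H_0$ with $H_b$ and commute with the total momentum. Moreover, $R_A=r_A\otimes1$ acts trivially on particle $4$, and $R_B=r_B\otimes1$ acts trivially on particle $3$.
\end{lemma}

\begin{proof}
Let $F(t)=\iota^*I_Ae^{-itH_A}W_-^Af$. The function $\ph I_A$ decreases rapidly in the internal coordinate of $A$. The internal energy of $A$ is positive on $\operatorname{supp}\hat f$. So \eqref{eq:moment} at $t=0$ and \eqref{eq:decay} give $F(t)=O(\la t\ra^{-\infty})$. By \eqref{eq:moment}, the moments of $F(t)$ grow at most polynomially. The Schwarz inequality then yields $\la x\ra^MF(t)=O(\la t\ra^{-\infty})$ for every $M$.

The function $e^{itH_b}\iota^*e^{-itH_A}W_-^Af$ has the derivative $-ie^{itH_b}F(t)$. It tends to $0$ as $t\to-\infty$, since $\iota^*e^{-itH_0}f\to0$. Hence it converges as $t\to+\infty$, at the stated rate, to
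\begin{equation}\label{eq:R}
R_Af=-i\int_\R e^{itH_b}F(t)\,dt .
\end{equation}
This formula shows that $\widehat{R_Af}$ is smooth. The intertwining relations follow from the definition as a limit, and they imply that the support is compact. The proof for $R_B$ is the same.
\end{proof}

\begin{lemma}\label{lm:points}
For all large $v$ there are points
\begin{gather*}
\xi^0=(m_1v_1,m_2v_2,m_3w_3,m_4w_4),\qquad\xi'^0=(m_1v_1',m_2v_2',m_3w_3',m_4w_4'),\\
\zeta^0=(m_0u,m_3w_3',m_4w_4)
\end{gather*}
with the following properties.
\begin{enumerate}
\item[\rm(1)] The velocities $u,v_j,v_j'$ are $ve+O(1)$, and $w_j,w_j'$ are $O(1)$. Also $v_1\ne v_2$, $v_1'\ne v_2'$, $|(w_3-w_4)\cdot e_\perp|\ge1$ and $|(w_3'-w_4')\cdot e_\perp|\ge1$.
\item[\rm(2)] There are $f,g\in\Dg$, with Fourier supports arbitrarily close to $\xi^0$ and $\xi'^0$, such that $\widehat{R_Af}(\zeta^0)\ne0$ and $\widehat{R_Bg}(\zeta^0)\ne0$.
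\item[\rm(3)] The three points have the same total momentum and the same energy, where the energy of $\zeta^0$ includes $E_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We first consider the particles of $A$ only. Let $f$ and $a$ have Fourier transforms in $C_0^\infty$, and let the velocities of $1$ and $2$ be distinct on $\operatorname{supp}\hat f$. Put $f_v=e^{im_0ve\cdot x_0}f$ and $a_v=e^{im_0ve\cdot x_0}a$. Let $I^s$ be $I_A$ with $x_1,x_2$ replaced by $x_1+se,x_2+se$, and let $\mathcal X=\int_\R I^sds$. We claim that
\begin{equation}\label{eq:eik}
v\la r_Af_v,a_v\ra\to-i\la\mathcal XW_-^{12}f,\iota a\ra\qquad(v\to\infty).
\end{equation}
By Galilean invariance and \eqref{eq:moment}, for large $v$,
\[
\|I_Ae^{-itH_{12}}W_-^{12}f_v\|+\|I_A\iota e^{-itH_b}a_v\|\le C\la vt\ra^{-2}.
\]
By Duhamel's formula, $e^{-itH_A}W_-^Af_v-e^{-itH_{12}}W_-^{12}f_v=O(1/v)$ uniformly in $t$. We insert this in \eqref{eq:R} and substitute $t=s/v$:
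\[
v\la r_Af_v,a_v\ra=-i\int_\R\la I^se^{-isH_{12}/v}W_-^{12}f,\iota e^{-isH_b/v}a\ra\,ds+O(1/v).
\]
Dominated convergence gives \eqref{eq:eik}.

(ii) The limit in \eqref{eq:eik} is nonzero for some $f$ and $a$. Suppose not, and write $y=x_1-x_2$. Then, for each value of $x_0-x_3$, the function $\mathcal X\ph$ of $y$ lies in the spectral subspace of $h_{12}$ for $(-\infty,0]$. Take the Fourier transform in $x_0-x_3\in e^\perp$. We find that
\[
\ph_q(y)=\big(\hat V_{13}(q)e^{im_2q\cdot y/m_0}+\hat V_{23}(q)e^{-im_1q\cdot y/m_0}\big)\ph(y),\qquad q\in e^\perp,
\]
lies in the same subspace. Hence $\|\nabla\ph_q\|\le C\|\ph_q\|$. By analyticity, there are arbitrarily large $q\in e^\perp$ with $(\hat V_{13}(q),\hat V_{23}(q))\ne0$. For these $q$ the Riemann--Lebesgue lemma gives $\|\nabla\ph_q\|\ge c|q|\|\ph_q\|>0$. This is a contradiction.

(iii) Thus, for large $v$, $\widehat{r_Af_v}$ is nonzero at a point $(m_0u,m_3w_3')$ of $\operatorname{supp}\hat a_v$. The same argument applies to $B$. After a Galilean transformation of $B$ by a velocity $O(1)$, the velocity of the pair is the same in both cases. We obtain $g_v$ with $\widehat{r_Bg_v}(m_0u,m_4w_4)\ne0$.

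The limit in \eqref{eq:eik} does not change if $f$ and $a$ are both multiplied by $e^{iRe_\perp\cdot x_3}$. Doing this at the outset with a large fixed $R$, we separate the $e_\perp$ components of the velocities of particle $3$ from those of particle $4$.

Let $f_0$ be the tensor product of $f_v$ with a function of $x_4$ whose Fourier transform is a narrow bump at $m_4w_4$. The linear functional $f\mapsto\widehat{R_Af}(\zeta^0)$ is nonzero at $f_0$. By a partition of unity, there is a point $\xi^0\in\operatorname{supp}\hat f_0$ in no neighborhood of which this functional vanishes. We find $\xi'^0$ in the same way. This gives (1) and (2). The intertwining relations give (3), and they identify the components $\xi_4^0$ and $\xi_3'^0$.
\end{proof}

\subsection{Factorization}
With $j=1,2$, define the lines
\begin{align*}
x_j(t)&=tv_j,&x_3(t)&=tw_3,&x_4(t)&=Tu+(t-T)w_4,\\
x_j'(t)&=Tu+(t-T)v_j',&x_3'(t)&=tw_3',&x_4'(t)&=Tu+(t-T)w_4',
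\end{align*}
and let $T\to+\infty$. By Lemma \ref{lm:points}\,(1), for large $v$ the vector $w_3-w_4$ is not parallel to $u-w_4$, so $x_3$ never meets $x_4$. Likewise $x_3'$ never meets $x_4'$. A comparison of the $e$ components shows that $x_j$ does not meet $x_4$ for $t\le0$, and that $x_j'$ does not meet $x_3'$ for $t\ge T$.

Since $m_0<4\min(m_1,m_2)$, Lemma \ref{lm:gamma} applies to both $A$ and $B$. So Lemma \ref{lm:cloud} holds for $A$ with the incoming lines and for $B$ with the outgoing lines, in both cases with $t_1=T/2$. We fix such a $v$.

\begin{lemma}\label{lm:fact2}
Let $\psi$ and $\psi'$ be $\eta$-packets along the incoming and the outgoing lines which have the form
\begin{align*}
\hat\psi&=e^{isE-iy\cdot\xi_4}\hat f,&&|s|\le\eta T,\\
\hat\psi'&=e^{is'E-iy'\cdot P-iy''\cdot\xi_3}\hat g,&&|s'-T|\le\eta T,
\end{align*}
with fixed $f$ and $g$. If $\eta$ is small, then $\la S\psi,\psi'\ra=\la R_A\psi,R_B\psi'\ra+O(T^{-\infty})$.
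\end{lemma}

\begin{proof}
Let $u_A=e^{-it_1H_A}W_-^A\psi$ and $u_B=e^{-it_1H_B}W_+^B\psi'$. By Lemma \ref{lm:cloud}, $\la S\psi,\psi'\ra=\la u_A,u_B\ra+O(T^{-\infty})$. The translations in $\psi$ commute with $H_A$, and those in $\psi'$ commute with $H_B$. So Lemma \ref{lm:R} gives
\[
\la\iota^*u_A,\iota^*u_B\ra=\la R_A\psi,R_B\psi'\ra+O(T^{-\infty}).
\]
It remains to show that $\la u_A,w\ra=O(T^{-\infty})$, where $w=(1-\iota\iota^*)u_B$.

By Lemma \ref{lm:cloud}, $u_B$ lives where $x_1$ and $x_2$, and hence $x_0$, lie in a ball at a distance $cT$ from $x_3$. The projection $\iota\iota^*$ acts only on $x_1-x_2$, and $\ph\in\Sg$. Therefore $w$ lives where $|x_j-x_3|\ge cT/2$ for $j=1,2$. For $\theta\in C_0^\infty(\R)$ it follows that
\begin{equation}\label{eq:swap}
\theta(H_A)w=\theta(H_{12})w+O(T^{-\infty}).
\end{equation}
Indeed, use \eqref{eq:cos} with $t=0$ for both operators. For $|s|\le c'T$, the two cosines applied to $w$ differ by $O(T^{-\infty})$, by Duhamel's formula and finite propagation speed. For $|s|\ge c'T$, the function $F_0$ decreases rapidly.

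Choose real cutoffs $\theta,\theta_P,\theta_4,\theta_3$, supported within $C\eta$ of the energy, the total momentum, $m_4w_4$ and $m_3w_3'$ respectively, such that
\[
u_A=\theta(H_A)\theta_P(P)\theta_4(D_4)u_A,\qquad w=\theta_3(D_3)w .
\]
By \eqref{eq:swap}, $\la u_A,w\ra=\la u_A,\Theta w\ra+O(T^{-\infty})$, where
\[
\Theta=\theta_P(P)\theta_4(D_4)\theta(H_{12})\theta_3(D_3).
\]
The four factors commute. By Lemma \ref{lm:points}\,(3), the operator
\[
h_{12}=H_{12}-E_0(P-D_3-D_4)-E_3(D_3)-E_4(D_4)
\]
is within $C\eta$ of $E_b$ on the range of $\Theta$. Since $E_b$ is simple and isolated, $\Theta=\Theta\iota\iota^*$ for small $\eta$. Thus $\Theta w=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th:main}\,(3).}
(i) Let $1\le p\le2$. Write $\lam=\sqrt{2E}$, $\lam^0=\lam(\xi^0)$, $\omega_4^0=m_4w_4/\lam^0$ and $b=u-w_4$. Define
\begin{align*}
\rho(\xi_4,E)&=\xi_4-\lam\omega_4^0,\\
\Phi(\xi_3,P,E)&=E_0(P-\xi_3-\lam\omega_4^0)+E_3(\xi_3)+E_4(\lam\omega_4^0)+E_b-E .
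\end{align*}
Then $\rho=0$ at $\xi^0$ and $\Phi=0$ at $\xi'^0$.

Let $\eta'$ be much smaller than the $\eta$ of Lemma \ref{lm:fact2}. Take nonnegative $\beta\in\Sg(\R^d)$ and $\gamma\in\Sg(\R)$ which are positive at $0$ and whose Fourier transforms are supported within $\eta'$ of $0$. Take $f$ and $g$ as in Lemma \ref{lm:points}\,(2), with Fourier supports within $\eta'$ of $\xi^0$ and $\xi'^0$. Our test functions are
\[
\hat f_T=e^{-iTb\cdot\rho}\beta(T\rho)\hat f,\qquad\hat g_T=e^{-iT\Phi}\gamma(T\Phi)\hat g .
\]

Let $s_0=b\cdot\omega_4^0/\lam^0$. At the base points,
\[
\nabla_{\xi_4,E}(-b\cdot\rho-s_0E)=(-b,0),\qquad
\nabla_{\xi_3,P,E}(-\Phi-s_0E)=(u-w_3',-u,1).
\]
Represent $\beta$ and $\gamma$ by their Fourier integrals. Then apply Fourier inversion and non-stationary phase in the variables $(\xi_4,E)$ and $(\xi_3,P,E)$, as in \S4. We see that $e^{-iTs_0H_0}f_T$ and $e^{-iTs_0H_0}g_T$ are, modulo $O(T^{-\infty})$, superpositions of packets as in Lemma \ref{lm:fact2}, of total mass $O(T^C)$. The common factor $e^{-iTs_0H_0}$ cancels on both sides of that lemma. Hence, modulo $O(T^{-\infty})$,
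\begin{equation}\label{eq:pair}
\la Sf_T,g_T\ra=\int e^{iT(\Phi-b\cdot\rho)}\beta(T\rho)\gamma(T\Phi)\,a(\zeta)\,d\zeta,\qquad a=\widehat{R_Af}\;\overline{\widehat{R_Bg}} .
\end{equation}
In this integral $\xi_3=\zeta_3$, $\xi_4=\zeta_4$, $P=\zeta_0+\zeta_3+\zeta_4$, and $E$ is the symbol of $H_b$. Therefore, with $b(\zeta)=\zeta_0/m_0-\zeta_4/m_4$,
\[
\Phi=E_0(\zeta_0+\rho)-E_0(\zeta_0)+E_4(\zeta_4-\rho)-E_4(\zeta_4)=b(\zeta)\cdot\rho+O(|\rho|^2).
\]
At $\zeta^0$ we have $\det(\partial\rho/\partial\zeta_4)=1-m_4|w_4|^2/(\lam^0)^2>0$. So we may use $\rho$ in place of $\zeta_4$ as a variable and substitute $\rho=\sigma/T$. By dominated convergence,
\begin{gather*}
T^d\la Sf_T,g_T\ra\to\int_{\rho=0}a(\zeta)\Psi(\zeta)J(\zeta)\,d\zeta_0d\zeta_3,\\
\Psi(\zeta)=\int_{\R^d}e^{i(b(\zeta)-b)\cdot\sigma}\beta(\sigma)\gamma(b(\zeta)\cdot\sigma)\,d\sigma,
\end{gather*}
where $J>0$ is a Jacobian.

The function $a\Psi$ is continuous, and it is nonzero at $\zeta^0$ because $b(\zeta^0)=b$. Multiply $\hat f$ by a nonnegative bump function of $(P,\xi_4)$, and $\hat g$ by one of $\xi_3$. This multiplies $a$ by a nonnegative function supported as close to $\zeta^0$ as we like. We may thus assume that the limit is nonzero. Then, for large $T$,
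\begin{equation}\label{eq:lower}
|\la Sf_T,g_T\ra|\ge cT^{-d}.
\end{equation}

(ii) We estimate the norms in \eqref{eq:far2}. For $\xi=\lam\omega$ we have $\rho=\lam(\omega_4-\omega_4^0)$. Hence every $\lam$-derivative of $\hat f_T(\lam\omega)$ is $O(\la T(\omega_4-\omega_4^0)\ra^{-\infty})$. The map $\omega\mapsto\omega_4\in\R^d$ is a submersion of $\Sigma$ on the support of $\hat f$, because $\xi_1\ne0$ there. It follows that
\[
[f_T]_p\le CT^{-d/p}.
\]

The function $\Phi-E_b$ is homogeneous of degree two in $\xi$. So, on the support of $\hat g$, where $\Phi$ is small,
\[
\lam\partial_\lam\Phi=2(\Phi-E_b)\ge|E_b| .
\]
This is where the binding energy enters. It gives $\|\hat g_T(\lam\omega)\|_{L^p(d\lam)}\le CT^{-1/p}$, uniformly in $\omega$. By the Hausdorff--Young inequality in $\lam$,
\[
[g_T]_{p'}\le CT^{-1/p}.
\]
Now \eqref{eq:far2} and \eqref{eq:lower} give $\|W_-\|_p\ge cT^{(d+1)/p-d}$ for all large $T$. Hence $\|W_-\|_p=\infty$ if $p<1+1/d$.

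(iii) Let $p>2$, and consider the three particles of $A$. By Lemma \ref{lm:points}\,(2), $r_Af\ne0$ for some $f$ whose Fourier support is so small that \eqref{eq:local} applies. Choose $a\in\Sg(\R^{2d})$ with $\la r_Af,a\ra\neq0$. By Lemma \ref{lm:R},
\[
\la r_Af,a\ra=\lim_{t\to+\infty}\la W_-^Ae^{-itH_0}f,\iota e^{-itH_b}a\ra .
\]
Here
\[
\|e^{-itH_0}f\|_p\le Ct^{-3d(1/2-1/p)},\qquad\|\iota e^{-itH_b}a\|_{p'}\le Ct^{2d(1/2-1/p)}.
\]
If $\|W_-\|_p$ were finite, \eqref{eq:local} would force the limit to vanish. So $W_-$ is unbounded in $L^p$, and Theorem \ref{th:main} is proved. \qed

\end{document}
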